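# The disc maximizes every eigenvalue sum of the Bergman self-commutator

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu_1\ge\mu_2\ge\cdots$ be the eigenvalues of $[T_z^*,T_z]$ on the Bergman space of a bounded plane domain $\Omega$. We prove that
$$\mu_1+\dots+\mu_n\le \frac{n}{n+1}\,\frac{|\Omega|}{\pi}\qquad(n\ge1),$$
with equality only for discs, up to sets of capacity zero. The theorem extends to all symbols with finite Dirichlet integral on all open Riemann surfaces. We also prove the Bell–Ferguson–Lundberg conjecture in its original form, and on pseudoconvex domains in $\mathbb C^d$. The main tool is an extension of Borchardt's determinant–permanent identity to bordered Riemann surfaces, which also extends the Peres–Virág theorem to these surfaces.

## 1. Introduction

Let $X$ be a connected open Riemann surface, for example a plane domain. Fix a holomorphic function $z$ on $X$ with $dz\neq0$ everywhere [GN]. It defines area $dA$, arclength $ds$ and $\partial=\partial/\partial z$. The Bergman space $A^2(X)$ consists of the holomorphic $h$ with $\|h\|^2=\frac1\pi\int_X|h|^2dA<\infty$. Intrinsically, it is the space of square-integrable holomorphic forms $h\,dz$.

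For a nonconstant $\phi\in\mathcal O(X)$, let $|\phi(X)|$ be the area of its image, without multiplicity, and put
$$D=\frac1\pi\int_X|\phi'|^2dA,\qquad \lambda=\inf_{F\in\mathcal O(X)}\sup_X|\bar\phi-F|.$$
By the Ahlfors–Beurling inequality (Lemma 6),
$$\lambda^2\le |\phi(X)|/\pi\le D. \tag{1}$$
When $\lambda<\infty$, define a bounded positive operator $C_\phi$ on $A^2(X)$ by
$$\langle C_\phi h,h\rangle=q_X(h):=\inf_{g\in\mathcal O(X)}\|\bar\phi h-g\|^2 .$$
Thus $C_\phi=H_{\bar\phi}^*H_{\bar\phi}$, where $H_{\bar\phi}$ is the Hankel operator. For bounded $\phi$ we have $C_\phi=[T_\phi^*,T_\phi]$, where $T_\phi$ is multiplication by $\phi$. For $\phi=z$ on the unit disc $\mathbb D$, the eigenvectors are $z^{k-1}$ and the eigenvalues are $1/(k(k+1))$, $k\ge1$.

### Previous results

Putnam's inequality [P] bounds the norm of a positive self-commutator by $1/\pi$ times the area of the spectrum. Bell, Ferguson and Lundberg [BFL] bounded $\|C_\phi\|$ from below by torsional rigidity. They conjectured that $\|C_\phi\|\le|\phi(X)|/2\pi$ for plane domains, and asked about pseudoconvex domains in $\mathbb C^d$.

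Olsen and Reguera [OR] proved $\|C_\phi\|\le D/2$ for simply connected domains. This settles the conjecture for univalent symbols on those domains. Fleeman and Khavinson [FK] treated equality in that setting. They pointed out that the bound without multiplicity remained open, and proposed the study of multiply connected domains.

For plane domains one has $\operatorname{tr}C_\phi=D$ [AFP, AFJP]. For sums of $n\geq2$ eigenvalues I know of no earlier bound in terms of $D$ better than this trace, even on the disc.

### New results

**Theorem 1.** *Let $X$ be any open Riemann surface, and let $\phi\in\mathcal O(X)$ be nonconstant with $|\phi(X)|<\infty$.*

*(a) We have $\|C_\phi\|\le\lambda^2/2\le|\phi(X)|/2\pi$.*

*(b) If $D<\infty$, then $C_\phi$ is trace class, and its eigenvalues $\mu_1\ge\mu_2\ge\cdots$ satisfy, for every $n\ge1$,*
$$\mu_1+\dots+\mu_n\le\Big(\frac1D+\frac1{n\lambda^2}\Big)^{-1}\le\frac n{n+1}\,D .$$

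*(c) If $D<\infty$, then for any fixed $n$ the equality $\mu_1+\dots+\mu_n=\frac n{n+1}D$ holds if and only if $\phi$ maps $X$ conformally onto a disc minus a relatively closed set of logarithmic capacity zero.*

Part (a) is the full conjecture of [BFL]. Part (b) says that the whole spectrum is weakly majorized by that of a disc. Hence
$$\sum_k f(\mu_k)\le\sum_k f\Big(\frac{D}{k(k+1)}\Big)$$
for every increasing convex $f$ with $f(0)=0$. In particular, we obtain the sharp Schatten bounds
$$\|H_{\bar\phi}\|_{S_p}^p\le D^{p/2}\sum_{k\ge1}(k(k+1))^{-p/2},\qquad 2\le p<\infty.$$

**Theorem 2.** *If $\Omega\subset\mathbb C^d$ is a pseudoconvex domain and $\phi\in H^\infty(\Omega)$, then $\|[T_\phi^*,T_\phi]\|\le|\phi(\Omega)|/2\pi$ on $A^2(\Omega)$.*

The constant is sharp in every dimension, as $\phi=z_1$ on the polydisc shows.

For a plane set $E$ of finite positive area, let $\mathcal A(E)=\min_B|E\triangle B|/|E|$, the minimum being over discs of the same area. Let $\Delta_\Omega$ be the Dirichlet Laplacian, $\Lambda(\Omega)$ the lowest eigenvalue of $-\Delta_\Omega$, and $\rho(\Omega)=4\int_\Omega(-\Delta_\Omega)^{-1}1\,dA$ the torsional rigidity.

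**Corollary 3.** *Let $\Omega$ be a plane domain of finite area. For all orthonormal holomorphic $h_1,\dots,h_n\in L^2(\Omega)$,*
$$\sum_{j=1}^n\langle(-\Delta_\Omega)^{-1}h_j,h_j\rangle\le\frac n{n+1}\,\frac{|\Omega|}{4\pi},$$
*and the constant is sharp for each $n$. Moreover, with $j_0$ the first positive zero of $J_0$,*
$$\rho(\Omega)\le\frac{|\Omega|^2}{2\pi}\Big(1-\frac{\mathcal A(\Omega)^2}{16}\Big)^2,\qquad \Lambda(\Omega)\ge\frac{\pi j_0^2}{|\Omega|}\Big(1+\frac{\mathcal A(\Omega)^2}{16}\Big).$$

Quadratic stability in the Saint-Venant and Faber–Krahn inequalities is due to Brasco, De Philippis and Velichkov [BDV]. Guerra, Machado and Ramos [GMR] obtained computable constants. Both papers treat all dimensions; the point here is the simple explicit constant in the plane.

The inequalities in (b) connect two classical theorems. The case $n=1$ contains Saint-Venant's inequality. For a smooth Jordan domain of perimeter $L$, the trace formula turns (b) into $(n+1)\sum_{k>n}\mu_k\ge|\Omega|/\pi$. Since $k^2\mu_k\to(L/2\pi)^2$ (see [BEMN]), the limit $n\to\infty$ is the isoperimetric inequality $L^2\ge4\pi|\Omega|$.

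### The identity behind Theorem 1

Call $Y\Subset X$ *regular* if it is a domain with real-analytic boundary. Let $K$ be its Bergman kernel, and let $\mathcal U$ be the space of real functions harmonic near $\overline Y$. For $u\in\mathcal U$, let $H_u$ be the Hardy space $H^2(Y)$ with the norm
$$\|f\|_u^2=\frac1{2\pi}\int_{\partial Y}|f|^2e^u\,ds,$$
and let $S_u$ be its reproducing kernel.

Let $\Gamma\subset\mathcal U$ be the group of functions $\log|f|^2$ with $f\in\mathcal O(\overline Y)$ zero-free. Conjugate periods modulo $4\pi$ identify $\mathcal U/\Gamma$ with a torus of dimension $r=b_1(Y)$. Choose $u_1,\dots,u_r\in\mathcal U$ with conjugate periods $4\pi\delta_{jk}$ on a homology basis. The symbol $\int\cdots du$ will denote the average over $u=\sum x_ku_k$, $x\in[0,1]^r$. On $\Gamma$-invariant functions this is the Haar integral.

**Theorem 4.** *For every regular $Y$, every $n$, and all $p_i,w_j\in Y$,*
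$$\det[K(p_i,w_j)]_{i,j=1}^n=\int\det[S_u(p_i,w_j)]\ \operatorname{per}[S_{-u}(p_i,w_j)]\,du .$$

For the disc this is Borchardt's identity [Bo]. The case $n=1$ is closely related to Fay's formula for a product of two Szegő kernels [F, Ch. 2].

Theorem 4 embeds $\bigwedge^nA^2(Y)$ isometrically into an average of the spaces $\bigwedge^nH_u\otimes\operatorname{Sym}^nH_{-u}$. The exterior factor will contribute $1/D$ in Theorem 1(b), and the symmetric factor $1/(n\lambda^2)$.

Peres and Virág [PV] used Borchardt's identity to show that, on a simply connected domain, the Gaussian analytic function with Szegő covariance has determinantal zeros. On an annulus, Katori and Shirai [KS] found a permanental–determinantal process instead. Randomizing the weight restores the determinantal law on every regular surface.

**Corollary 5.** *Choose $u$ at random with law $du$. Given $u$, let $f=\sum\zeta_ke_k$, where $(e_k)$ is an orthonormal basis of $H_u$ and the $\zeta_k$ are independent standard complex Gaussians. Then the zeros of $f$ form the determinantal process with kernel $K$ with respect to $dA/\pi$.*

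## 2. Preliminaries

### The Cauchy transform

The following is the argument of Ahlfors and Beurling [AB], with the remainder retained.

**Lemma 6.** *Let $E\subset\mathbb C$ be open with area $\pi R^2<\infty$, and put $b(\zeta)=\frac1\pi\int_E\frac{dA(w)}{\zeta-w}$. Then $\bar\zeta-b$ is holomorphic in $E$, and $|b|\le R\,(1-\mathcal A(E)^2/16)$.*

*Proof.* The first assertion holds because $\bar\partial b=1_E$. For the second, scale to $R=1$. After translating and rotating $E$, the value $|b(\zeta)|$ equals $\frac1\pi\int_E\operatorname{Re}(1/w)\,dA$.

The set $B_t=\{\operatorname{Re}(1/w)>1/(2t)\}$ is a disc of radius $t$, and the corresponding integral over it equals $t$. Write $|E\setminus B_1|=\pi\delta$, so that $\delta\ge\mathcal A(E)/2$. Maximizing separately inside and outside $B_1$ gives
$$|b(\zeta)|\le\sqrt{1-\delta}+\sqrt{1+\delta}-1\le1-\delta^2/4.\qquad\square$$

Taking $E=\phi(X)$ and $F=\bar\phi-b\circ\phi$ proves (1), and more precisely
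$$\lambda^2\le\frac{|\phi(X)|}{\pi}\Big(1-\frac{\mathcal A(\phi(X))^2}{16}\Big)^2. \tag{2}$$

### Hardy spaces

Fix a regular $Y$. We use these classical facts; see [Be, Fo, R].

- $\mathcal O(\overline Y)$ is dense in $A^2(Y)$ and in $H^2=H^2(Y)$, and $H^2\subset L^4(Y)$ continuously.
- A function $f\in L^2(\partial Y)$ belongs to $H^2$ if and only if $\int_{\partial Y}fg\,dz=0$ for all $g\in H^2$.
- Zeros, principal parts and periods can be prescribed freely on an open Riemann surface.
- Harmonic functions in $Y$ with real-analytic boundary values extend across $\partial Y$.

Let $L^2_u$ be $L^2(\partial Y)$ with the norm $\|\cdot\|_u$, and let $\Pi_u$ be its orthogonal projection onto $H_u$. The formula $\Pi_u=(\Pi_0e^u|_{H^2})^{-1}\Pi_0e^u$ shows that $\Pi_u$ depends smoothly on $u$.

Write $dz=i\nu\,ds$ on $\partial Y$, and define
$$J_uf=e^u\,\overline{f\nu}.$$
This is an antiunitary map $L^2_u\to L^2_{-u}$. By the second fact, it maps $H_u^\perp$ onto $H_{-u}$, and hence $H_u$ onto $H_{-u}^\perp$. For $f,g\in H^2$ and $\xi$ smooth near $\overline Y$, Green's formula gives
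$$\langle\partial\xi,fg\rangle=\frac1{2\pi}\int_{\partial Y}\xi\,\overline{fg\nu}\,ds=\langle\xi J_uf,g\rangle_{-u}. \tag{3}$$
The inner product on the left is that of $L^2(Y,dA/\pi)$.

For $a\in Y$, choose $c_a$ meromorphic near $\overline Y$ whose only pole is at $a$, with principal part $1/(z-z(a))$. Put $S_a^u=S_u(\cdot,a)$, and define the Garabedian kernel $L_a^u=J_uS_a^u$. For $g\in H^2$,
$$\frac1{2\pi i}\int_{\partial Y}gL_a^u\,dz=\langle g,S_a^u\rangle_u=g(a).$$
Thus $L_a^u-c_a\in H^2$. Since $L_a^u\perp H_{-u}$, we have
$$L_a^u=(1-\Pi_{-u})c_a. \tag{4}$$

## 3. Proof of Theorem 4

We show that the integrand is a sum of Jacobian determinants in the variable $u$.

For $a\ne b$ put $\ell_{ab}(u)=L_a^u(b)$. Let $\ell_{aa}(u)$ be the constant term in the Laurent expansion of $L_a^u$ at $a$.

**Step 1: variation of the weight.** Let $\xi\in\mathcal U$, and let $\dot L$ be the derivative of $L_a^u$ in the direction $\xi$. By (4), $\dot L\in H^2$. Differentiating $\langle L_a^u,g\rangle_{-u}=0$ for fixed $g\in H^2$ gives
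$$\langle\dot L,g\rangle_{-u}=\langle\xi L_a^u,g\rangle_{-u}.$$
Take $g=S_b^{-u}$ and use (3). For all $a,b$, including $a=b$, we obtain
$$d\ell_{ab}(\xi)=\dot L(b)=\langle\partial\xi,\ S_a^uS_b^{-u}\rangle. \tag{5}$$

**Step 2: translation by $\Gamma$.** Let $\gamma=\log|f|^2\in\Gamma$. Then
$$S_a^{u+\gamma}=\frac{S_a^u}{f\,\overline{f(a)}},\qquad L_a^{u+\gamma}=\frac f{f(a)}L_a^u .$$
In particular, the integrand in Theorem 4 is $\Gamma$-invariant. Also,
$$\ell_{ab}(u+\gamma)=\frac{f(b)}{f(a)}\ell_{ab}(u)\quad(a\ne b),\qquad \ell_{aa}(u+\gamma)=\ell_{aa}(u)+\partial\gamma(a). \tag{6}$$

**Step 3: averaging the Jacobians.** We may assume that the $w_j$ are distinct, since otherwise both sides of the identity vanish. Write $\ell_{jk}=\ell_{w_jw_k}$.

Fix $\xi_1,\dots,\xi_n\in\mathcal U$. Let $W$ be the real span of these functions and $u_1,\dots,u_r$, so that $W/(W\cap\Gamma)=\mathcal U/\Gamma$. Call a differential form on $W$ *invariant* if translations by $W\cap\Gamma$ preserve it. If $\eta$ is a smooth invariant $(n-1)$-form, then
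$$\int d\eta(\xi_1,\dots,\xi_n)\,du=0, \tag{7}$$
because the integrand is a sum of directional derivatives of smooth functions on the torus.

For a permutation $\sigma$, set
$$\Theta_\sigma=d\ell_{1,\sigma(1)}\wedge\dots\wedge d\ell_{n,\sigma(n)} .$$

Suppose that $\sigma(k)\ne k$ for some $k$. Then $\Theta_\sigma=\pm d\eta$, where
$$\eta=\ell_{k,\sigma(k)}\bigwedge_{j\ne k}d\ell_{j,\sigma(j)}.$$
By (6), translation by $\log|f|^2$ multiplies $\eta$ by $\prod_jf(w_{\sigma(j)})/f(w_j)=1$. Thus $\eta$ is invariant, and $\Theta_\sigma$ has mean zero by (7).

Suppose that $\sigma=\mathrm{id}$. Let $\kappa_j$ be the linear function $\kappa_j(u)=\partial u(w_j)$. By (6), the function $\ell_{jj}-\kappa_j$ is invariant. Expanding the wedge product shows that $\Theta_{\rm id}-d\kappa_1\wedge\dots\wedge d\kappa_n$ is the differential of an invariant form.

Summing over $\sigma$ and using (5) and (7), we obtain
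$$\int\sum_\sigma\det\big[\langle\partial\xi_i,\,S^u_{w_j}S^{-u}_{w_{\sigma(j)}}\rangle\big]_{i,j}\,du=\det[\partial\xi_i(w_j)]_{i,j}. \tag{8}$$
By multilinearity, (8) also holds for complex harmonic $\xi_i$.

**Step 4: evaluation.** Let $\xi_i$ be the harmonic function with boundary values $\overline{c_{p_i}}$. By (3) and the residue theorem, $\langle\partial\xi_i,h\rangle=\overline{h(p_i)}$ for $h\in\mathcal O(\overline Y)$. Hence $\partial\xi_i=K(\cdot,p_i)$. The complex conjugate of (8) is now
$$\int\sum_\sigma\det\big[S_u(p_i,w_j)S_{-u}(p_i,w_{\sigma(j)})\big]\,du=\det[K(p_i,w_j)].$$
The integrand equals
$$\sum_{\sigma,\tau}\operatorname{sgn}\tau\prod_iS_u(p_i,w_{\tau(i)})\,S_{-u}(p_i,w_{\sigma\tau(i)})=\det[S_u(p_i,w_j)]\operatorname{per}[S_{-u}(p_i,w_j)].\qquad\square$$

## 4. Proof of Theorem 1(a) and (b)

Fix a regular $Y\Subset X$. Let $C_u$ be the self-commutator of multiplication by $\phi$ on $H_u$, so that
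$$\langle C_uf,f\rangle_u=\|(1-\Pi_u)\bar\phi f\|_u^2.$$
Subtracting a holomorphic function from $\bar\phi$, as in [AS], gives
$$\|C_u\|\le\lambda^2. \tag{9}$$

We need the familiar trace formula for $C_u$ in the following precise form.

**Lemma 7.** *There is a tensor $E\in H_u\otimes H_{-u}$, with Schmidt decomposition $E=\sum s_k\,e_k\otimes\tilde e_k$, such that*
$$C_u=\sum s_k^2\langle\cdot,e_k\rangle e_k,\qquad C_{-u}=\sum s_k^2\langle\cdot,\tilde e_k\rangle\tilde e_k,$$
$$\langle E,S_a^u\otimes S_a^{-u}\rangle=\phi'(a),\qquad \sum s_k^2=\frac1\pi\int_Y|\phi'|^2dA\le D .$$

*Proof.* The norms occurring in the average $\int du$ are uniformly equivalent to $\|\cdot\|_0$. By the Schur product theorem and the case $n=1$ of Theorem 4, $cK-S_uS_{-u}$ is a positive definite kernel for some $c$. Hence multiplication $m:H_u\otimes H_{-u}\to A^2(Y)$ is bounded. Put $E=m^*\phi'$. By (3),
$$\langle E,f\otimes g\rangle=\langle J_u(\bar\phi f),g\rangle_{-u}.$$
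Sum the squared moduli over an orthonormal basis $(g)$ of $H_{-u}=J_u(H_u^\perp)$. The result is $\langle C_uf,f\rangle_u$. This proves the formula for $C_u$, and the formula for $C_{-u}$ follows by symmetry.

Since $L_a^u\perp H_{-u}$ and $(\phi-\phi(a))L_a^u\in H^2$,
$$(mE)(a)=\langle E,S_a^u\otimes S_a^{-u}\rangle=\langle(\phi-\phi(a))L_a^u,S_a^{-u}\rangle_{-u}=\phi'(a).$$
Finally, $\|E\|^2=\langle mE,\phi'\rangle=\|\phi'\|^2_{A^2(Y)}$. $\square$

### The embedding

For $\mathbf p\in Y^n$ define
$$k_{\mathbf p}=\bigwedge_jK(\cdot,p_j),\qquad f^u_{\mathbf p}=\bigwedge_jS^u_{p_j},\qquad b^u_{\mathbf p}=\bigvee_jS^{-u}_{p_j}.$$
Exterior and symmetric products are normalized so that their inner products are determinants and permanents. The vectors $k_{\mathbf p}$ span a dense subspace of $\bigwedge^nA^2(Y)$. By Theorem 4, the map $k_{\mathbf p}\mapsto(f^u_{\mathbf p}\otimes b^u_{\mathbf p})_u$ extends to an isometry
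$$\iota:\ \bigwedge\nolimits^nA^2(Y)\longrightarrow\int^\oplus\Big(\bigwedge\nolimits^nH_u\Big)\otimes\operatorname{Sym}^nH_{-u}\,du .$$

For an operator $A$, let $\widehat A$ be the sum of the actions of $A$ on the $n$ factors of a tensor power. Then $[\widehat A^*,\widehat A]=\widehat{[A^*,A]}$.

Let $M$ be $\widehat{T_\phi}$ on $\bigwedge^nA^2(Y)$. On the direct integral, let $M_1$ and $M_2$ be $\widehat{T_\phi}$ acting on the exterior and the symmetric factor respectively. The three adjoints multiply the respective kernel vectors by the same number $\overline{\sum\phi(p_j)}$. So for $0\le\theta\le1$ and $Z=\theta M_1+(1-\theta)M_2$,
$$Z^*\iota=\iota M^*,\qquad M=\iota^*Z\iota .$$
Consequently $\|M\Psi\|\le\|Z\iota\Psi\|$ and $\|M^*\Psi\|=\|Z^*\iota\Psi\|$. Since $M_1$ commutes with $M_2^*$, it follows that
$$[M^*,M]\le\iota^*\big(\theta^2[M_1^*,M_1]+(1-\theta)^2[M_2^*,M_2]\big)\iota .$$

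On $\bigwedge^nH_u$, the norm of $\widehat{C_u}$ is the sum of the $n$ largest eigenvalues of $C_u$. By (9) and Lemma 7, it is at most
$$D_n:=\min(D,n\lambda^2).$$
On $\operatorname{Sym}^nH_{-u}$, the norm of $\widehat{C_{-u}}$ is $n\|C_{-u}\|=n\|C_u\|$.

Take $\Psi=h_1\wedge\dots\wedge h_n$ with the $h_j$ orthonormal in $A^2(Y)$. We conclude that
$$\sum_jq_Y(h_j)\le\theta^2D_n+(1-\theta)^2n\int\|C_u\|\,\|(\iota\Psi)(u)\|^2du\le\theta^2D_n+(1-\theta)^2n\lambda^2. \tag{10}$$

### Exhaustion

Exhaust $X$ by increasing regular domains $Y_m$. Then $q_{Y_m}(h)\uparrow q_X(h)$ for $h\in A^2(X)$. Indeed, the minimizers $\bar\phi h-g_m$, extended by zero, are bounded in $L^2$. Any weak limit has the form $\bar\phi h-g$ with $g\in\mathcal O(X)$.

Let $h_1,\dots,h_n$ be orthonormal in $A^2(X)$, and let $h_j^m$ be their Gram–Schmidt orthonormalization in $A^2(Y_m)$. The Gram matrices tend to the identity, so
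$$\sum_jq_{Y_m}(h_j^m)\to\sum_jq_X(h_j).$$
By (10), $\sum_jq_X(h_j)\le\theta^2D_n+(1-\theta)^2n\lambda^2$.

Taking $n=1$ and $\theta=1/2$ proves (a). If $D<\infty$, use $D_n\le D$ and take $\theta=n\lambda^2/(D+n\lambda^2)$. Together with (1), this proves (b). The sums are bounded by $D$, so $C_\phi$ is trace class. $\square$

## 5. Proof of Theorem 1(c)

Relatively closed sets of capacity zero are removable for square-integrable holomorphic functions [C, §VI]. The stated condition is therefore sufficient.

Conversely, suppose that equality holds for some $n$. Then (b) forces equality throughout (1). Hence $\phi$ is injective, since otherwise an open set would be covered twice. By (2), $\mathcal A(\phi(X))=0$. We may therefore assume that
$$X\subset\mathbb D,\qquad |\mathbb D\setminus X|=0,\qquad \phi=z,\qquad D=\lambda=1 .$$

Let $h_1,\dots,h_n$ be orthonormal eigenvectors for $\mu_1,\dots,\mu_n$, and let $V$ be their span. Apply (10) on $Y_m$ to $\Psi_m=\bigwedge_jh_j^m$, with $\theta=n/(n+1)$. It gives
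$$\int(1-\|C_u\|)\,\|(\iota\Psi_m)(u)\|^2du\to0.$$
So there are $\varepsilon_m\to0$ such that the part of $\iota\Psi_m$ outside
$$G_m=\{u:\|C_u\|\ge1-\varepsilon_m\}$$
has norm tending to zero. Below, $o(1)$ is uniform in $u\in G_m$ for fixed points of $X$.

**Step 1: on $G_m$ the kernels approach those of the disc.** Let $T$ be multiplication by $z$ on $H_u$. Let $e,\tilde e$ be the leading Schmidt vectors in Lemma 7. Since $|z|\le1$ and $\|Te\|^2-\|T^*e\|^2\ge1-\varepsilon_m$,
$$\|T^*e\|=o(1),\qquad \|(1-|z|^2)e\|_u=o(1).$$

For $p\in X$ put $y_p=e/(1-\bar pz)$, so that $y_p=e+\bar pTy_p$. Then
$$\langle y_p,e\rangle=1+o(1),\qquad (T^*-\bar p)y_p=T^*e-\bar p\,\Pi_u\big((1-|z|^2)y_p\big)=o(1).$$
Every $f\in H_u$ orthogonal to $S_p^u$ equals $(T-p)g$ with $\|g\|\le\|f\|/\operatorname{dist}(p,\partial Y_m)$. Thus $y_p$ is within $o(1)$ of a multiple of $S^u_p$. Pairing with $e$ determines the multiple, and gives
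$$S_p^u=\overline{e(p)}\,(y_p+o(1)). \tag{11}$$
Also,
$$\langle y_w,y_p\rangle=\langle y_w,e\rangle+p\langle T^*y_w,y_p\rangle=1+p\bar w\langle y_w,y_p\rangle+o(1).$$
Therefore
$$S_u(p,w)=e(p)\overline{e(w)}\Big(\frac1{1-p\bar w}+o(1)\Big).$$

The same formulas hold for $-u$ and $\tilde e$. Since $\sum s_k^2\le1$ and $s_1\to1$, we have $E=e\otimes\tilde e+o(1)$. Lemma 7 and (11) give $1=e(p)\tilde e(p)(1+o(1))$. By Borchardt's identity,
$$\det[S_u(p_i,w_j)]\operatorname{per}[S_{-u}(p_i,w_j)]=\det[(1-p_i\bar w_j)^{-2}]+o(1). \tag{12}$$

**Step 2: the eigenvectors extend to $\mathbb D$.** Put $\Psi(\mathbf p)=\det[h_j(p_i)]$. Then $\Psi(\mathbf p)=\lim_m\langle\iota\Psi_m,\iota k_{\mathbf p}\rangle$, and the norms $\|k_{\mathbf p}\|$ stay bounded as $m\to\infty$.

Split this inner product over $G_m$ and its complement. By Cauchy–Schwarz and (12), every finite linear combination satisfies
$$\Big|\sum_sc_s\Psi(\mathbf p^s)\Big|^2\le\sum_{s,t}c_s\bar c_t\det\big[(1-p_i^s\,\overline{p_j^t})^{-2}\big].$$
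By the Riesz representation theorem, $\Psi$ is the restriction of an element of $\bigwedge^nA^2(\mathbb D)$. The functions $\Psi(\cdot,p_2,\dots,p_n)$ span $V$, so $V\subset A^2(\mathbb D)$.

**Step 3: the complement has capacity zero.** The $h_j$ are orthonormal in $A^2(\mathbb D)$, and $q_X\le q_{\mathbb D}$ on $V$. Hence
$$\frac n{n+1}=\sum q_X(h_j)\le\sum q_{\mathbb D}(h_j)\le\frac n{n+1}.$$
The eigenvalues for the disc are simple, so $V=\operatorname{span}(1,\dots,z^{n-1})$. The nonnegative form $q_{\mathbb D}-q_X$ has trace zero on $V$, so it vanishes there. In particular $q_X(1)=\|\bar z\|^2$, which means that $\bar z\perp A^2(X)$.

Suppose that $\mathbb D\setminus X$ had positive capacity. It would carry a compactly supported probability measure $\omega$ of finite logarithmic energy. Then $g(z)=\int(z-w)^{-1}d\omega(w)$ would belong to $A^2(X)$, while
$$\langle g,\bar z\rangle=\int(1-|w|^2)\,d\omega(w)>0.$$
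This is a contradiction. $\square$

## 6. Proofs of the corollaries

**Corollary 3.** For $h\in A^2(\Omega)$, let $w=4(-\Delta_\Omega)^{-1}h\in W^{1,2}_0(\Omega)$. Then $\bar\partial(-\partial w)=h$ and $\partial w\perp A^2(\Omega)$. Thus, for $\phi=z$,
$$q_\Omega(h)=\|\partial w\|^2=4\langle(-\Delta_\Omega)^{-1}h,h\rangle .$$
The first assertion now follows from Theorem 1(b), with equality for normalized monomials on a disc.

Taking $h=1$ in Theorem 1(a) gives $\rho(\Omega)\le|\Omega|\lambda^2/2$, and (2) gives the bound for $\rho$. The Kohler-Jobin inequality [KJ, Br] states that discs minimize $\rho\Lambda^2$ among plane open sets of finite area. Hence
$$\Lambda(\Omega)|\Omega|\ge\pi j_0^2\big(1-\mathcal A(\Omega)^2/16\big)^{-1},$$
which implies the last assertion. $\square$

**Corollary 5.** Fix distinct $p_1,\dots,p_n\in Y$. Let $S^0$ be the reproducing kernel of the subspace of $H_u$ vanishing at these points. By the Gaussian zero formula [HKPV, §3.4], the joint intensity given $u$, with respect to $dA/\pi$, is
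$$\frac{\operatorname{per}[(\partial_p\partial_{\bar w}S^0)(p_i,p_j)]}{\det[S_u(p_i,p_j)]}.$$

Choose $\beta\in\mathcal O(\overline Y)$ with simple zeros at the $p_j$ and no others. Let $v\in\mathcal U$ equal $u+\log|\beta|^2$ on $\partial Y$. Then $S^0(p,w)=\beta(p)\overline{\beta(w)}S_v(p,w)$, so the numerator equals
$$\prod_j|\beta'(p_j)|^2\operatorname{per}[S_v(p_i,p_j)].$$

The functions $\beta L^{-v}_{p_j}/\beta'(p_j)$ lie in $H_u\ominus\beta H^2$ and take the values $\delta_{ij}$ at $p_i$. They form the basis dual to $(S^u_{p_j})$. Taking Gram determinants, and using that $J_{-v}$ is antiunitary, gives
$$\frac1{\det[S_u(p_i,p_j)]}=\frac{\det[S_{-v}(p_i,p_j)]}{\prod_j|\beta'(p_j)|^2}.$$

The conditional intensity is therefore $\det[S_{-v}(p_i,p_j)]\operatorname{per}[S_v(p_i,p_j)]$. Since $v-u$ does not depend on $u$, the class of $-v$ is uniformly distributed on $\mathcal U/\Gamma$. By Theorem 4, the averaged intensity is $\det[K(p_i,p_j)]$. $\square$

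## 7. Proof of Theorem 2

This proof is independent of Theorem 4. Assume that $\phi$ is nonconstant, and let $b$ be the function of Lemma 6 for $E=\phi(\Omega)$. Fix $R^2>|E|/\pi$, and put
$$v=b\circ\phi,\qquad\tau=R^2-|v|^2>0,\qquad\psi=\log\tau .$$

Let $\Omega'\Subset\Omega$ be smooth and pseudoconvex, and let $h\in A^2(\Omega)$. Define $q_{\Omega'}$ as before, using Lebesgue measure $dV$. Since $\bar\phi-v$ is holomorphic,
$$q_{\Omega'}(h)\le\int_{\Omega'}|v|^2|h|^2dV.$$
We shall prove the complementary bound
$$q_{\Omega'}(h)\le\int_{\Omega'}\tau|h|^2dV. \tag{13}$$
Adding the two gives $2q_{\Omega'}(h)\le R^2\|h\|^2$. The theorem then follows by exhaustion, as in Section 4, and by letting $R^2\downarrow|E|/\pi$.

Write $\partial\psi=\gamma\,\partial\phi$, where $|\gamma|^2\le N$ on $\overline{\Omega'}$. For $\varepsilon>0$, use the Kähler metric and weight
$$|W|_g^2=|W\phi|^2+\varepsilon|W|^2,\qquad e^{-N\varepsilon|z|^2},$$
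where $W=\sum W^j\partial_j$ and $|W|$ is its Euclidean norm. All integrals below are over $\Omega'$ with respect to $e^{-N\varepsilon|z|^2}dV$, and $\operatorname{div}$ is the divergence for this measure.

Let $\alpha=\sum\alpha_{\bar k}\,d\bar z_k\wedge dz_1\wedge\dots\wedge dz_d$ be smooth up to the boundary and in the domain of $\bar\partial^*$. Put $W^j=\sum g^{j\bar k}\alpha_{\bar k}$. Then $W$ is tangent to the boundary, and $\|\bar\partial^*\alpha\|^2=\int|\operatorname{div}W|^2$. The Morrey–Kohn–Hörmander identity for $(d,1)$-forms on a Kähler manifold (see [Bn, H]), together with pseudoconvexity, gives
$$Q(\alpha):=\|\bar\partial\alpha\|^2+\|\bar\partial^*\alpha\|^2\ge\int\big(|\bar\partial W|_g^2+N\varepsilon|W|^2\big). \tag{14}$$

On $E$ we have $\partial\bar\partial|b|^2=1+|\partial b|^2\ge1$. Therefore
$$-\sum\psi_{j\bar k}W^j\overline{W^k}\ge\frac{|W\phi|^2}\tau+|W\psi|^2 .$$
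Tangency gives $\int\overline W(W\psi)=-\int\overline{\operatorname{div}W}\;W\psi$. Expanding the left side, we obtain
$$\int\Big(\frac{|W\phi|^2}\tau+|W\psi|^2\Big)\le\int\Big(|\operatorname{div}W|\,|W\psi|+|\bar\partial W|_g\,|W|_g\,|\partial\psi|_g\Big).$$
Since $|\partial\phi|_g\le1$,
$$|W|_g^2|\partial\psi|_g^2\le|W\psi|^2+N\varepsilon|W|^2.$$
Apply $xy\le(x^2+y^2)/2$ to both products. The terms $|W\psi|^2$ cancel, and (14) gives
$$\int\frac{|W\phi|^2}\tau\le\frac12\int|\operatorname{div}W|^2+\frac12\int\big(|\bar\partial W|_g^2+N\varepsilon|W|^2\big)\le Q(\alpha).$$

The $\bar\partial$-closed form $\eta=h\,\bar\partial\bar\phi\wedge dz_1\wedge\dots\wedge dz_d$ therefore satisfies
$$|\langle\eta,\alpha\rangle|^2=\Big|\int h\,\overline{W\phi}\Big|^2\le Q(\alpha)\int\tau|h|^2 .$$
Hörmander's density lemma and duality argument [H] yield a function $f$ with $\bar\partial f=\bar\partial(\bar\phi h)$ and $\int|f|^2\le\int\tau|h|^2$. The weight tends uniformly to $1$ as $\varepsilon\to0$, which proves (13). $\square$
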